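\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Cat}{\mathsf{C}}

\begin{document}

\title{Hyperbolic volume and the number of planar matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The angles of a Delaunay triangulation, or of an ideal polyhedron, solve a flow problem on a bipartite graph, and the geometric solution is the one which maximizes a hyperbolic volume. We show that for every bipartite graph on the sphere or the torus this volume, divided by $\pi$, is a lower bound for the logarithm of the number of perfect matchings. The inequality has no error term, allows arbitrary weights, and is asymptotically sharp. It improves the bounds of Schrijver and Gurvits on these graphs.

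As consequences we find the best constant in the planar van der Waerden problem, show that Baxter's critical free energy bounds that of every planar Ising ferromagnet, and prove that a hyperbolic polyhedron with $\tau$ spanning trees has volume less than $\pi\log\tau$. We also show that the Kashaev invariant of a non-split alternating link satisfies $|\langle K\rangle_N|\le\det(K)^{N-1}$, and that the volume conjecture implies the Vol-Det conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

In the papers \cite{rvol,rcomb} Rivin constructs a Delaunay triangulation with prescribed dihedral angles in two steps. The first is linear. Each triangle has to distribute a total angle of $\pi$ among its three edges, and each edge has to receive its dihedral angle. This is a flow problem on a bipartite graph, and the inequalities which characterize ideal polyhedra \cite{steiner} are the conditions for it to be feasible. The second step is to maximize, over all flows, the hyperbolic volume $\sum\Lambda(\alpha)$, where $\alpha$ runs over the angles and $\Lambda$ is the Lobachevsky function.

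The first step has a clear combinatorial meaning, and one would like to know what the \emph{volume} says about the graph. For certain lattices the answer is known. Cohn, Kenyon and Propp \cite{ckpropp} found the same volume in the entropy of domino tilings, and Kenyon \cite{kenyon} found it in the dimer model on every periodic isoradial graph. These identities come from exact solutions, and give no information about a graph without such a structure. For finite graphs there is the Vol-Det conjecture of Champanerkar, Kofman and Purcell \cite{ckp}. It asserts that the volume of a hyperbolic alternating link is less than $2\pi$ times the logarithm of its determinant, which is again a number of perfect matchings.

The goal of this paper is to show that the lattice identities are the extreme cases of an inequality which holds for all planar graphs. Let $G$ be a bipartite graph on the sphere or the torus, with positive edge weights $w_e$, and let $Z(G,w)$ be the total weight of its perfect matchings. Let $x_e\ge0$ be any numbers which add up to $1$ at every vertex. Then (Theorems \ref{mainthm} and \ref{torus})
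\begin{equation}\label{main}
\log Z(G,w)\ \ge\ \sum_e x_e\log w_e+\frac1\pi\sum_e\Lambda(\pi x_e).
\end{equation}

The closest earlier result is the inequality which Gurvits \cite{gurvits} deduced from the work of Schrijver \cite{schrijver}. It holds for all bipartite graphs, and has the Bethe entropy $-x\log x+(1-x)\log(1-x)$ in place of $\Lambda(\pi x)/\pi$. It is asymptotically attained by graphs which look locally like trees. Inequality \eqref{main} is stronger, and the role of the trees is taken over by the isoradial lattices. (A different extremal property of the isoradial models, among Harnack curves with given boundary, is due to Kenyon and Okounkov \cite{ko}.)

Several extremal problems are settled by \eqref{main}. Write $\Cat=0.9159\ldots$ for Catalan's constant.
\begin{itemize}
\item A doubly stochastic $n\times n$ matrix with planar support has permanent at least $(e^{2\Cat/\pi}/4)^n$. A cubic planar bipartite graph with $2n$ vertices has at least $(1.3813\ldots)^n$ perfect matchings. The constants are those of the square and hexagonal lattices, and are best possible (Theorem \ref{vdw}).
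\item The formula of Onsager and Baxter for the critical Ising model is a lower bound for every planar graph and all ferromagnetic couplings (Theorem \ref{ising}).
\item A hyperbolic polyhedron whose $1$-skeleton has $\tau$ spanning trees has volume less than $\pi\log\tau$. When hyperideal vertices are allowed, the constant $\pi$ is best possible (Theorem \ref{right} and Corollary \ref{allpoly}). For ideal polyhedra there is a finer inequality, from which Rivin's cutset conditions, in their non-strict form, follow in a limit (Theorem \ref{ideal}).
\end{itemize}

In addition, the method applies to links. We show that $|\langle K\rangle_N|\le\det(K)^{N-1}$ for every non-split alternating link and every $N$, and that Kashaev's volume conjecture implies the Vol-Det conjecture (Theorem \ref{kashaev} and Corollary \ref{voldet}). We do not prove the Vol-Det conjecture itself. What remains of it is a geometric statement in which no counting occurs, Conjecture \ref{conj}.

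The idea of the proof is to count $M$-tuples of matchings with a phase attached to each. The phases are powers of $e^{\pi i/(M+1)}$, and at this root of unity the sum can be evaluated as a product of sines. The triangle inequality then bounds the number of terms from below, and the Lobachevsky function appears as $M\to\infty$. The ingredients come from the theory of quantum $\mathfrak{sl}_M$ webs, and are credited at the end of section \ref{planar}, but the argument given here is elementary.

The paper is arranged as follows. Section \ref{back} collects the background. In section \ref{reg} we prove an inequality for a simple model, and in section \ref{planar} we show that every planar graph is an instance of that model. Section \ref{periodic} treats the torus and the question of sharpness. The applications to polyhedra, to counting problems and to links occupy sections \ref{poly}, \ref{apps} and \ref{links}.

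\section{Background}\label{back}

\subsection{The Lobachevsky function}
Let
$$\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt .$$
Then $\Lambda(\pi-\theta)=-\Lambda(\theta)$, so that $\Lambda$ vanishes at $0$, $\pi/2$ and $\pi$. Also $\Lambda(\pi/4)=\Cat/2$.

Consider a convex polygon inscribed in a circle in $\mathbf C$, whose sides cut off arcs of angular measure $2\alpha_1,\dots,2\alpha_k$, so that $\sum\alpha_i=\pi$. In the upper half-space model of $\mathbf H^3$, the convex hull of its vertices and $\infty$ has volume $\sum\Lambda(\alpha_i)$; see \cite{milnor}. For $k=3$ this is the ideal tetrahedron with dihedral angles $\alpha_i$.

\begin{lemma}\label{lob}
If $\alpha,\beta\ge0$ and $\sigma=\alpha+\beta$ lies in $(0,\pi]$, then
$$\Lambda(\alpha)+\Lambda(\beta)\le2\Lambda(\sigma/2)<\Lambda(\sigma)+\sigma\log2 .$$
An ideal tetrahedron with a dihedral angle $\theta$ has volume at most $2\Lambda(\theta/2)$.
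\end{lemma}

\begin{proof}
The derivative of $\Lambda(\alpha)+\Lambda(\sigma-\alpha)$ is $\log(\sin(\sigma-\alpha)/\sin\alpha)$, which is non-negative for $\alpha\le\sigma/2$. This gives the first inequality. The derivative of $2\Lambda(\sigma/2)-\Lambda(\sigma)$ is $\log(2\cos(\sigma/2))<\log2$, which gives the second.

By the first inequality, the tetrahedron has volume at most $\Lambda(\theta)+2\Lambda((\pi-\theta)/2)$. This equals $2\Lambda(\theta/2)$, since both vanish at $0$ and their derivatives agree.
\end{proof}

Let $M\ge1$ be an integer. For real $t$ put $q^t=e^{\pi it/(M+1)}$, and let
$$[k]=\frac{q^k-q^{-k}}{q-q^{-1}},\qquad [k]!=\prod_{j=1}^k[j],\qquad
\{k\}!=\prod_{j=1}^k2\sin\frac{\pi j}{M+1}.$$
The numbers $[1],\dots,[M]$ are positive, while $[M+1]=0$. The symmetry of the sine gives
\begin{equation}\label{refl}
\{k\}!\,\{M-k\}!=\{M\}!=M+1\qquad(0\le k\le M).
\end{equation}
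For $0\le k\le a\le M$ we write
$$\qb ak=\frac{[a]!}{[k]!\,[a-k]!}=\frac{\{a\}!}{\{k\}!\,\{a-k\}!}.$$
By \eqref{refl},
\begin{equation}\label{binom}
\qb Mk=1,\qquad \qb{M-a}{b}=\qb{a+b}{b}\quad(a+b\le M).
\end{equation}
Finally, comparing a sum with an integral,
\begin{equation}\label{asym}
-\frac1M\log\{k\}!=\frac1\pi\Lambda\Big(\frac{\pi k}M\Big)+o(1)
\end{equation}
as $M\to\infty$, uniformly in $0\le k\le M$.

\subsection{Matchings}
Graphs may have multiple edges. Let $G$ be a finite bipartite graph with $n$ black and $n$ white vertices, and let $w:E(G)\to(0,\infty)$. We write
$$Z(G,w)=\sum_\mu\prod_{e\in\mu}w_e,$$
where $\mu$ runs over the perfect matchings. If $w\equiv1$ we write $Z(G)$.

\begin{definition}
A \emph{flow} on $G$ is a function $x:E(G)\to[0,1]$ whose sum over the edges at each vertex is $1$. Its \emph{volume} is
$$\mathcal V(x)=\sum_e\Lambda(\pi x_e).$$
\end{definition}

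Thus $\mathcal V(x)$ is the total volume of $n$ ideal pyramids, one for each white vertex. The flows form a rational polytope, whose vertices are the perfect matchings.

\subsection{Spanning trees}\label{trees}
Let $\Gamma$ be a connected graph on the sphere, and fix a vertex $v_0$ and a face $f_0$ incident to it. Form a planar bipartite graph $G_\Gamma$ as follows. The black vertices are the edges of $\Gamma$. The white vertices are the vertices and faces of $\Gamma$ other than $v_0$ and $f_0$. Each edge of $\Gamma$ is joined to its two ends and to the faces on its two sides, when these are present.

Temperley's bijection \cite{kpw} identifies the spanning trees of $\Gamma$ with the perfect matchings of $G_\Gamma$. A vertex $v\ne v_0$ is matched with the first edge of the path from $v$ to $v_0$ in the tree. In particular $Z(G_\Gamma)$ is the number $\tau(\Gamma)$ of spanning trees. More generally, given conductances $c_e>0$, put the weight $c_e$ on the edges which join $e$ to its ends, and $1$ on the others. The total weight of the matchings is then
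$$\tau(\Gamma,c)=\sum_{\text{trees }T}\ \prod_{e\in T}c_e .$$

\section{A row of registers}\label{reg}

Fix a set $I=\{1,\dots,M\}$ of \emph{colors}, and consider a row of $r$ registers, each holding a subset of $I$. A \emph{state} is a sequence $(A_1,\dots,A_r)$ of subsets, and its \emph{size} is the vector $(|A_1|,\dots,|A_r|)$. A register is \emph{full} if it holds $I$. We fix an initial state $o$, in which some registers at the left end are full and all the others are empty.

A \emph{transfer} is an instruction to move $k$ colors from a given register to a given neighbor of it. It is carried out by choosing $k$ colors which are in the first register and not in the second, and moving them. The effect on the size does not depend on the choice. If the source has size $b$ and the target has size $a$ before the transfer, its \emph{amplitude} is
$$\bigg(\qb bk\qb{a+k}k\bigg)^{1/2}.$$

\begin{definition}
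A \emph{program} is a sequence of transfers along which the size, starting from that of $o$, stays in $\{0,\dots,M\}^r$ and returns to its initial value. A \emph{run} of the program is a way of carrying out all of its transfers in order, starting from $o$.
\end{definition}

A run ends at $o$, since $o$ is the only state of its size.

\begin{theorem}\label{runs}
The number of runs of a program is at least the product of the amplitudes of its transfers.
\end{theorem}

We will compute one matrix coefficient in two ways. Let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\mathbf Z^r$. By a \emph{model} we mean a complex vector space with a basis, together with operators $E_i,F_i$ ($1\le i<r$), subject to the following conditions. Each basis vector has a size in $\{0,\dots,M\}^r$, and exactly one, also called $o$, has the size of the initial state. The operator $E_i$ adds $\epsilon_i-\epsilon_{i+1}$ to the size, and $F_i$ subtracts it. On vectors of size $a$,
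\begin{equation}\label{comm}
E_iF_j-F_jE_i=\delta_{ij}\,[a_i-a_{i+1}].
\end{equation}

\begin{lemma}\label{unique}
For any word $W$ in the letters $E_i,F_i$, the coefficient of $o$ in $Wo$ is the same in all models.
\end{lemma}

\begin{proof}
If $W$ contains a subword $E_iF_j$, use \eqref{comm} to exchange the two letters. The extra term is a shorter word, multiplied by a number which depends only on $W$ and on the size of $o$. By induction on the length, and on the number of pairs in which an $E$ stands to the left of an $F$, we may assume that every $F$ stands to the left of every $E$.

Adding $\epsilon_i-\epsilon_{i+1}$ to the size of $o$ always leads out of $\{0,\dots,M\}^r$. Hence $E_io=0$, and $o$ has coefficient zero in every vector in the image of $F_i$. The coefficient is therefore $1$ for the empty word and $0$ for any other word of this form.
\end{proof}

\begin{lemma}\label{first}
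There is a model, with the states as basis, having the following property. For $0\le k\le M$, the matrix entry of $E_i^k/[k]!$ between two states has modulus $1$ if a transfer of $k$ colors from register $i+1$ to register $i$ can lead from the first to the second, and is $0$ otherwise. The same holds for $F_i^k/[k]!$ and transfers in the opposite direction.
\end{lemma}

\begin{proof}
For a color $c$, let $e_{i,c}$ move $c$ from register $i+1$ to register $i$, and let it annihilate the states in which this is impossible. Let $f_{i,c}$ make the opposite move. Let $h_{i,c}$ be the diagonal operator with values $1_{c\in A_i}-1_{c\in A_{i+1}}$. Then
\begin{equation}\label{classical}
e_{i,c}f_{j,c}-f_{j,c}e_{i,c}=\delta_{ij}h_{i,c}.
\end{equation}
This is immediate for $i=j$ and for $|i-j|\ge2$. For $|i-j|=1$ both products vanish, since each either removes $c$ twice from one register or inserts it twice.

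The operator $e_{j,c}$ increases $h_{i,c}$ by $\kappa_{ij}$, and $f_{j,c}$ decreases it by $\kappa_{ij}$, where $\kappa_{ij}=2,-1,0$ for $|i-j|=0,1,\ge2$ respectively. Operators which belong to different colors commute. Put
$$\varphi_{i,c}=\frac12\Big(\sum_{d<c}h_{i,d}-\sum_{d>c}h_{i,d}\Big),\qquad
E_{i,c}=q^{\varphi_{i,c}}e_{i,c},\qquad F_{i,c}=q^{\varphi_{i,c}}f_{i,c},$$
and let $E_i=\sum_cE_{i,c}$ and $F_i=\sum_cF_{i,c}$.

We check \eqref{comm}. Let $c\ne d$, and let $s$ be the sign of $d-c$. Applied to a state, each of $E_{i,c}F_{j,d}$ and $F_{j,d}E_{i,c}$ acts as $e_{i,c}f_{j,d}$ multiplied by $q$ to the power
$$\varphi_{i,c}+\varphi_{j,d}+s\kappa_{ij}/2,$$
evaluated on that state. So these two operators commute, and only the terms with $c=d$ contribute to $E_iF_j-F_jE_i$. Since $\varphi_{i,c}$ and $\varphi_{j,c}$ do not involve the color $c$, equation \eqref{classical} gives
$$E_iF_j-F_jE_i=\delta_{ij}\sum_cq^{2\varphi_{i,c}}h_{i,c}.$$
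Let $t_c=\sum_{d\le c}h_{i,d}-\sum_{d>c}h_{i,d}$. As $h_{i,c}\in\{0,\pm1\}$, we have $h_{i,c}=[h_{i,c}]$, and the term with index $c$ equals $(q^{t_c}-q^{t_{c-1}})/(q-q^{-1})$. The sum telescopes to $[a_i-a_{i+1}]$, because $t_M=-t_0=a_i-a_{i+1}$.

Comparing exponents in the same way shows that $E_{i,d}E_{i,c}=q^2E_{i,c}E_{i,d}$ for $c<d$. Also $E_{i,c}^2=0$. The sum of $q^{2\,\mathrm{inv}(\sigma)}$ over the permutations $\sigma$ of $k$ letters is $q^{k(k-1)/2}[k]!$, and so
$$\frac{E_i^k}{[k]!}=q^{k(k-1)/2}\sum_{c_1<\dots<c_k}E_{i,c_1}\cdots E_{i,c_k}.$$
Different sets of colors lead to different states, which proves the assertion for $E_i$. The argument for $F_i$ is the same, with $q^{-2}$ in place of $q^2$.
\end{proof}

\begin{lemma}\label{second}
There is a model with one basis vector for each $a\in\{0,\dots,M\}^r$, in which the matrix entries of $E_i^k/[k]!$ and $F_i^k/[k]!$ are the amplitudes of the corresponding transfers.
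\end{lemma}

\begin{proof}
Denote the basis vectors by $|a\rangle$, and put
$$u_i|a\rangle=[a_i+1]^{1/2}|a+\epsilon_i\rangle,\qquad
d_i|a\rangle=[a_i]^{1/2}|a-\epsilon_i\rangle .$$
Since $[0]=[M+1]=0$, these operators are well defined, and the identities $u_id_i=[a_i]$ and $d_iu_i=[a_i+1]$ hold on all basis vectors, including those with $a_i=0$ or $a_i=M$. This is the point at which the value of $q$ matters.

Operators with different indices commute. Let $E_i=u_id_{i+1}$ and $F_i=d_iu_{i+1}$. For $i\ne j$ no index occurs both on a $u$ and on a $d$ in $E_iF_j$, so $E_i$ and $F_j$ commute. Moreover
$$E_iF_i-F_iE_i=[a_i][a_{i+1}+1]-[a_i+1][a_{i+1}]=[a_i-a_{i+1}].$$
Finally, if $a_i=a$ and $a_{i+1}=b$, the entry of $E_i^k/[k]!$ is
$$\frac{\big([a+1]\cdots[a+k]\cdot[b]\cdots[b-k+1]\big)^{1/2}}{[k]!},$$
which is the amplitude. The case of $F_i$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runs}]
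Let $W$ be the product, in the order of the program, of the operators $E_i^k/[k]!$ and $F_i^k/[k]!$ which correspond to its transfers. In the model of Lemma \ref{first}, the coefficient of $o$ in $Wo$ is a sum of numbers of modulus $1$, one for each run. In the model of Lemma \ref{second}, it is the product of the amplitudes. The two coefficients are equal by Lemma \ref{unique}, and the triangle inequality finishes the proof.
\end{proof}

\section{The inequality for planar graphs}\label{planar}

Let $G$ be a bipartite graph with $n$ vertices in each class. An \emph{$M$-flow} on $G$ is a function $m:E(G)\to\mathbf Z_{\ge0}$ whose sum at each vertex is $M$. A \emph{coloring} of $m$ assigns to each edge a set $S_e\subset I$ with $m_e$ elements, in such a way that the sets at each vertex form a partition of $I$. Let $\mathcal N(m)$ be the number of colorings. The edges which carry a given color form a perfect matching, and hence
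\begin{equation}\label{power}
Z(G,w)^M=\sum_m\mathcal N(m)\prod_ew_e^{m_e}.
\end{equation}

\begin{theorem}\label{color}
If $G$ is planar, then every $M$-flow satisfies
$$\mathcal N(m)\ \ge\ \frac{(M+1)^n}{\prod_e\{m_e\}!}.$$
\end{theorem}

\begin{proof}
Replacing an edge by a path of three edges, with flows $m_e$, $M-m_e$, $m_e$, changes neither side, by \eqref{refl}. We may therefore assume that $G$ is simple, and that it is drawn in the plane with straight edges and with its vertices at distinct heights. We will write a program whose runs are the colorings of $m$. It uses three kinds of transfers, whose amplitudes are read off from \eqref{binom}. Below, $a=|A|$ and $b=|B|$.

\begin{description}
\item[Exchange] An empty register can change places with a neighbor holding $A$, by a transfer of $a$ colors from the neighbor. A full register can do so by a transfer of $M-a$ colors to the neighbor. In both cases there is exactly one way to carry out the transfer, and the amplitude is $1$.

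\item[Merging and splitting] Suppose that neighboring registers hold $A$ and $B$, with $a+b\le M$. A transfer of $b$ colors from the second to the first can be carried out exactly when $A\cap B=\emptyset$, and produces $A\cup B$ and $\emptyset$. The reverse transfer splits a set into two parts of prescribed sizes, in all possible ways. Both have amplitude $\qb{a+b}{b}^{1/2}$.

\item[Merging and splitting complements] Suppose that the registers hold $I\setminus A$ and $I\setminus B$, with $a+b\le M$. A transfer of $b$ colors from the first to the second can be carried out exactly when $A\cap B=\emptyset$, and produces $I\setminus(A\cup B)$ and $I$. The reverse transfer splits the missing colors in all possible ways. Both have amplitude $\qb{M-a}{b}^{1/2}=\qb{a+b}{b}^{1/2}$.
\end{description}

Sweep a horizontal line upwards across the drawing. To the edges which cross the line we assign registers, in the same order from left to right. The register of $e$ holds $S_e$ if the lower end of $e$ is white, and holds $I\setminus S_e$ if the lower end is black. All other registers are \emph{idle}, and each of them is full or empty. By exchanges, idle registers can be moved out of the way or brought wherever they are needed. At the start all registers are idle, and we take sufficiently many of each kind.

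Suppose that the line reaches a black vertex $v$. The edges which arrive from below are consecutive on the line, and their registers hold the sets $S_e$. Merge them one at a time. This can be done exactly when the sets are disjoint, and leaves one register holding their union $U$. (If no edge arrives, use an idle empty register.) Now split the missing colors $I\setminus U$ among the edges which leave upwards, using idle full registers. The registers of these edges then hold $I\setminus S_e$, where the sets $S_e$ form an arbitrary partition of $I\setminus U$ with the prescribed sizes. (If no edge leaves, then $U=I$ and the register becomes idle.)

At a white vertex, do the same with sets and complements interchanged. When the line has passed all the vertices, every register is idle. Transfers preserve the sum of the sizes, so further exchanges restore the state $o$.

By construction, the runs of this program correspond bijectively to the colorings of $m$. Let $u$ be the total flow on the edges arriving at $v$ from below. The square of the product of the amplitudes used at $v$ is
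$$\frac{\{u\}!}{\prod_{e\text{ below }v}\{m_e\}!}\cdot
\frac{\{M-u\}!}{\prod_{e\text{ above }v}\{m_e\}!}
=\frac{M+1}{\prod_{e\ni v}\{m_e\}!}.$$
There are $2n$ vertices and each edge has two ends, so the product of all the amplitudes is $(M+1)^n/\prod_e\{m_e\}!$. Apply Theorem \ref{runs}.
\end{proof}

\begin{theorem}\label{mainthm}
Let $G$ be a planar bipartite graph with positive weights $w$. For every flow $x$ on $G$,
$$\log Z(G,w)\ \ge\ \sum_ex_e\log w_e+\frac{\mathcal V(x)}\pi .$$
\end{theorem}

\begin{proof}
By continuity we may assume that $x$ is rational. Let $M$ be a multiple of its denominators, and let $m=Mx$. Keep only this term in \eqref{power}. By Theorem \ref{color},
$$\log Z(G,w)\ge\sum_ex_e\log w_e-\frac1M\sum_e\log\{Mx_e\}!.$$
Let $M\to\infty$ and use \eqref{asym}.
\end{proof}

\begin{corollary}\label{entropy}
Choose a perfect matching of a planar bipartite graph with probability proportional to its weight, and let $p_e$ be the probability that it contains $e$. The entropy of this distribution is at least $\mathcal V(p)/\pi$.
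\end{corollary}

\begin{proof}
The function $p$ is a flow, and the entropy is $\log Z(G,w)-\sum p_e\log w_e$.
\end{proof}

\medskip\noindent
\textit{Remark.} Theorem \ref{mainthm} is never weaker than the bound of Gurvits. Indeed, let
$$d(x)=\Lambda(\pi x)/\pi+x\log x-(1-x)\log(1-x).$$
Then $d(0)=0$ and $d(1-x)=-d(x)$, and the partial fraction expansion of the cotangent gives
$$d''(x)=-\sum_{k\ge1}\Big(\frac1{k+x}-\frac1{k+1-x}\Big).$$
So $d$ is concave, non-negative and subadditive on $[0,1/2]$. It follows that $\sum d(x_e)\ge0$ at every vertex: if one value $x_e$ exceeds $1/2$, the others contribute at least $d(1-x_e)$.

\medskip\noindent
\textit{Remark.} The sum with phases used above is, up to normalization, the evaluation of a web by Murakami, Ohtsuki and Yamada \cite{moy}. Writing a web as a word in the operators $E_i,F_i$ is the ladder calculus of Cautis, Kamnitzer and Morrison \cite{ckm}. The model of Lemma \ref{second} is a truncation of Hayashi's oscillator representation \cite{hayashi}. Its existence reflects the familiar fact that all the simple objects for $SU(M)$ at level one are invertible. The relation between webs and powers of the dimer partition function is studied in \cite{dks}, and its quantum version in \cite{dkopt}. The product formula is also an analogue of Glynn's formula for the coefficients of $\det^{p-1}$ modulo a prime $p$ \cite{glynn}. We are not aware of an earlier use of these facts to bound the number of matchings.

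\section{Periodic graphs and sharpness}\label{periodic}

We recall Kasteleyn's theory; see \cite{kasteleyn,kos}. A \emph{Kasteleyn signing} of a bipartite graph on a surface is a choice of signs on the edges whose product around each face with $2k$ sides is $(-1)^{k+1}$. On the sphere and the torus such a signing exists if the faces are disks and the two classes of vertices have the same size. Let $K$ be the signed and weighted matrix of adjacencies between black and white vertices. On the sphere, $Z(G,w)=|\det K|$.

Now let $G$ be such a graph on the torus, with $n_0$ vertices in each class, and let $\widetilde G$ be its lift to the plane. Fix a lift of each vertex. If an edge joins the chosen lift of its black end to the translate by $(k,l)\in\mathbf Z^2$ of the chosen lift of its white end, multiply its contribution to $K$ by $z_1^kz_2^l$. This gives a matrix $K(z)$. The \emph{free energy} of $\widetilde G$ is the Mahler measure
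$$\mathfrak m(G,w)=\int\log|\det K(z)|\,dz,$$
where $dz$ is the invariant probability measure on $|z_1|=|z_2|=1$.

Let $H_L$ be a sequence of finite weighted plane bipartite graphs, with uniformly bounded degrees and weights, and with $n_L$ vertices in each class. Say that $H_L$ \emph{approximates} $\widetilde G$ if the following holds for every $R$. All but $o(n_L)$ of the black vertices of $H_L$ have a neighborhood of radius $R$ which is isomorphic, with its faces and weights, to that of a black vertex of $\widetilde G$, and the $n_0$ orbits of black vertices occur asymptotically equally often. The next lemma is the standard semicontinuity of the determinant.

\begin{lemma}\label{upper}
If $H_L$ approximates $\widetilde G$, then
$$\limsup_{L\to\infty}\frac{\log Z(H_L,w)}{n_L}\le\frac{\mathfrak m(G,w)}{n_0}.$$
\end{lemma}

\begin{proof}
We may assume that $H_L$ has a perfect matching. Choose a Kasteleyn signing of each component, and let $K_L$ be the resulting matrix. A closed walk of length $2k$ in $\widetilde G$ is, modulo $2$, the boundary of a set of faces within a bounded distance of its starting point. Its sign is determined by those faces. Counting closed walks, we obtain
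$$\frac1{n_L}\tr\psi(K_LK_L^*)\longrightarrow\frac1{n_0}\int\tr\psi\big(K(z)K(z)^*\big)\,dz$$
for every polynomial $\psi$. All the spectra lie in a fixed compact interval, so the same holds for $\psi(t)=\frac12\log(t+\varepsilon)$ with $\varepsilon>0$. For this $\psi$ the left side is at least $n_L^{-1}\log|\det K_L|$. As $\varepsilon\to0$, the right side decreases to $\mathfrak m(G,w)/n_0$.
\end{proof}

\begin{theorem}\label{torus}
Let $G$ be a weighted bipartite graph on the torus, all of whose faces are disks. For every flow $x$ on $G$,
$$\log Z(G,w)\ \ge\ \mathfrak m(G,w)\ \ge\ \sum_ex_e\log w_e+\frac{\mathcal V(x)}\pi .$$
Consequently \eqref{main} holds for every bipartite graph which embeds in the torus.
\end{theorem}

\begin{proof}
The first inequality holds because $|\det K(z)|\le Z(G,w)$ for $|z_1|=|z_2|=1$.

For the second we may assume that $Mx$ is integral for some $M$. Draw $G$ with polygonal edges. Take a square in the plane which consists of $L^2$ fundamental domains, and whose boundary avoids the vertices and is transverse to the edges. Keep the $2n_0L^2$ vertices inside the square, and the edges which lie entirely inside it. Any other edge $e$ at one of these vertices has an initial arc which runs to the boundary. Replace that arc by $Mx_e$ parallel stubs.

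There are $O(L)$ stubs, and as many come from black vertices as from white ones. We can join black stubs to white stubs in pairs by disjoint arcs outside the square: join two neighboring stubs of different kinds, discard them, and repeat. Give each new edge the weight $1$ and the flow $1/M$.

The result is a planar graph $H_L$ with a flow, and $H_L$ approximates $\widetilde G$. By Theorem \ref{mainthm},
$$\log Z(H_L,w)\ge L^2\Big(\sum_ex_e\log w_e+\frac{\mathcal V(x)}\pi\Big)-O(L).$$
The second inequality now follows from Lemma \ref{upper}.

For the last assertion, note that both sides of \eqref{main} are additive over components, and that a connected graph on the torus which has a face other than a disk is planar.
\end{proof}

Suppose that $\widetilde G$ is \emph{isoradial}, that is, every face is inscribed in a circle of radius $1$ whose center lies in the face. The ends of an edge $e$ and the centers of the two adjacent faces then form a rhombus. Let $2\theta_e$ be its angle at the ends of $e$. The numbers $x_e=\theta_e/\pi$ form a flow. For the weights $w_e=2\sin\theta_e$, Kenyon's formula \cite{kenyon,detiliere} reads
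\begin{equation}\label{iso}
\mathfrak m(G,w)=\frac1\pi\sum_e\big(\theta_e\log(2\sin\theta_e)+\Lambda(\theta_e)\big).
\end{equation}
Thus \emph{the second inequality of Theorem \ref{torus} is an equality for every periodic isoradial graph with these weights}. When the angles are rational multiples of $\pi$, the graphs $H_L$ of the proof show that Theorem \ref{mainthm} is asymptotically sharp as well.

We will use two cases of \eqref{iso}. With unit weights, the free energy per black vertex is $2\Cat/\pi$ for the square lattice and $3\Lambda(\pi/3)/\pi$ for the hexagonal lattice.

\section{Volumes of polyhedra}\label{poly}

Let $P$ be a convex ideal polyhedron. Denote its exterior dihedral angles by $\theta_e$. They add up to $2\pi$ at each vertex. Place one vertex at $\infty$, and call the edges and faces which contain it \emph{vertical}. The other faces project to the cells of a Delaunay tessellation of a convex polygon.

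For such a face $f$ and an edge $e$ of it, let $2\alpha(f,e)$ be the arc which $e$ cuts off from the circumscribed circle. Put $\alpha(f,e)=0$ if $f$ is vertical and $e$ is not. Then \cite{rvol}
\begin{equation}\label{angles}
\sum_{e}\alpha(f,e)=\pi,\qquad \alpha(f,e)+\alpha(f',e)=\pi-\theta_e,\qquad
\vol P=\sum_{f,e}\Lambda(\alpha(f,e)).
\end{equation}
The first equation holds for every non-vertical face, and the second for every non-vertical edge with adjacent faces $f,f'$. These two are the equations of the linear program of \cite{rcomb}.

\begin{theorem}\label{ideal}
Let $P$ be a convex ideal polyhedron with $1$-skeleton $\Gamma$, and let $v_0$ be a vertex. For all conductances $c_e>0$,
$$\vol P+\sum_{v\ne v_0}\ \sum_{e\ni v}\Big(\Lambda\Big(\frac{\theta_e}2\Big)+\frac{\theta_e}2\log c_e\Big)\ \le\ \pi\log\tau(\Gamma,c).$$
\end{theorem}

\begin{proof}
Place $v_0$ at $\infty$, and let $f_0$ be a vertical face. On the graph $G_\Gamma$ of section \ref{trees}, put $x(v,e)=\theta_e/2\pi$ for $v\ne v_0$, and put $x(f,e)=\alpha(f,e)/\pi$ for non-vertical $e$. The sum of $x$ is then $1$ at every vertex $v\neq v_0$, at every non-vertical face and at every non-vertical edge.

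Let $e_1,\dots,e_k$ be the vertical edges in cyclic order, with $f_0$ between $e_k$ and $e_1$, and let $f_i$ be the face between $e_i$ and $e_{i+1}$. Let $s_i=(\theta_{e_1}+\dots+\theta_{e_i})/2\pi$, so that $s_0=0$ and $s_k=1$. Put
$$x(f_i,e_i)=1-s_i,\qquad x(f_i,e_{i+1})=s_i\qquad(1\le i<k).$$
The sum at $f_i$ is $1$, and the sum at $e_i$ is $s_{i-1}+(s_i-s_{i-1})+(1-s_i)=1$. So $x$ is a flow. The two values at $f_i$ make opposite contributions to $\mathcal V(x)$. The assertion is now Theorem \ref{mainthm}.
\end{proof}

\medskip\noindent
\textit{Remark.} Let $S$ be a non-empty set of vertices not containing $v_0$. Take $c_e=t$ on the edges inside $S$ and $c_e=1$ elsewhere, so that $\tau(\Gamma,c)=O(t^{|S|-1})$ as $t\to\infty$. The theorem gives $\sum_{e\subset S}\theta_e\le\pi(|S|-1)$. Equivalently, the exterior angles on the edges which leave $S$ add up to at least $2\pi$. Apart from strictness, these are the cutset conditions of \cite{steiner,rcomb}.

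\medskip
For a connected plane graph $\Gamma$, with any choice of $v_0$ and $f_0$, let $\mathcal V(\Gamma)$ be the largest volume of a flow on $G_\Gamma$. Theorem \ref{mainthm} gives $\mathcal V(\Gamma)\le\pi\log\tau(\Gamma)$. We will need the strict inequality.

\begin{lemma}\label{strict}
If $\Gamma$ has at least two edges, no loops and no cut vertex, then $\mathcal V(\Gamma)<\pi\log\tau(\Gamma)$.
\end{lemma}

\begin{proof}
Let $x$ be a flow of largest volume. Let $e_0$ be an edge incident to $v_0$ and $f_0$, let $v_1$ be its other end, and let $f_1$ be the face on its other side. Let $e_1\ne e_0$ be the other edge of $f_1$ at $v_1$. Put $s=x(v_1,e_1)+x(f_1,e_1)$.

Suppose that $s=0$. Then $x$ is a flow on the graph obtained from $G_\Gamma$ by deleting the edge $(v_1,e_1)$. That graph has fewer than $\tau(\Gamma)$ perfect matchings, because a spanning tree of $\Gamma-v_1$, together with $e_1$, gives a matching which uses the deleted edge. Apply Theorem \ref{mainthm} to it.

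Suppose that $s>0$. In $G_\Gamma$ the vertex $e_0$ has just the two neighbors $v_1$ and $f_1$. Delete it and identify these neighbors. The two edges from $e_1$ to $v_1$ and $f_1$ become parallel, and we replace them by one edge of weight $2$ and flow $s$. The new graph is planar, it carries a flow, and its matchings have total weight $\tau(\Gamma)$. The two deleted edges at $e_0$ made opposite contributions to $\mathcal V(x)$. Theorem \ref{mainthm} gives
$$\pi\log\tau(\Gamma)\ge\mathcal V(x)+\pi s\log2+\Lambda(\pi s)-\Lambda(\pi x(v_1,e_1))-\Lambda(\pi x(f_1,e_1)),$$
and the right side exceeds $\mathcal V(x)$ by Lemma \ref{lob}.
\end{proof}

For every $3$-connected planar graph $\Gamma$ there is a right-angled ideal polyhedron $R(\Gamma)$, its \emph{rectification}, whose $1$-skeleton is the medial graph of $\Gamma$. Every right-angled ideal polyhedron arises in this way. (Both facts follow from the characterization in \cite{steiner}.) The vertices of $R(\Gamma)$ are the edges of $\Gamma$, and its faces are the vertices and faces of $\Gamma$. Thus $G_\Gamma$ is the graph of incidences between the vertices and faces of $R(\Gamma)$, with two adjacent faces deleted.

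\begin{theorem}\label{right}
For every $3$-connected planar graph, $\vol R(\Gamma)<\pi\log\tau(\Gamma)$. The constant $\pi$ cannot be replaced by a smaller one.
\end{theorem}

\begin{proof}
Color the faces of $R=R(\Gamma)$ as on a checkerboard, and direct each edge so that it has a dark face on its left. The boundary of each face is then a directed cycle, and incoming and outgoing edges alternate at each vertex.

Place a vertex at $\infty$. Let $g_1,g_2$ be the faces along one of its incoming edges, and delete the two faces along the other. Extend the definition of $\alpha$ by setting $\alpha(g_i,e)=\pi/2$ for both vertical edges $e$ of $g_i$. For a vertex $p$ of a remaining face $f$, put
$$x(f,p)=\alpha(f,e)/\pi,$$
where $e$ is the edge of $f$ which is directed into $p$.

The sum of $x$ at each remaining face is $1$. By \eqref{angles}, each non-vertical edge contributes $1/2$ to the sum at its head. So does each of the two edges directed out of $\infty$, since it lies on exactly one of $g_1,g_2$. Hence the sum is $1$ at every vertex other than $\infty$. At $\infty$ it is also $1$, with $1/2$ coming from each $g_i$. Thus $x$ is a flow. Since $\Lambda(\pi/2)=0$, its volume is $\vol R$, and Lemma \ref{strict} gives the inequality.

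For the second assertion, take the hemispheres of radius $1/2$ centered at the points of $\mathbf Z^2$ and of $(\mathbf Z+\frac12)^2$. The region which lies above all of them, and over the square $[0,L]\times[\frac12,L+\frac12]$, is a right-angled ideal polyhedron of volume $4\Cat L^2$. The corresponding graphs $G_\Gamma$ have $2L^2+O(L)$ vertices in each class. Apart from $O(L)$ vertices near the boundary, they are pieces of the square lattice. Only the two remaining vertical faces have unbounded degree, and there are $O(L^2)$ ways to match them. Applying Lemma \ref{upper} to what is left gives $\pi\log\tau(\Gamma)\le(4\Cat+o(1))L^2$.
\end{proof}

Belletti \cite{belletti} proved that $\vol R(\Gamma)$ is the supremum of the volumes of the proper generalized hyperbolic polyhedra with $1$-skeleton $\Gamma$. This class contains all convex polyhedra of finite volume, as well as the polyhedra with hyperideal vertices, whose volume is measured after truncation.

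\begin{corollary}\label{allpoly}
Every proper generalized hyperbolic polyhedron with $1$-skeleton $\Gamma$ has volume less than $\pi\log\tau(\Gamma)$, and $\pi$ is the best constant for this class.
\end{corollary}

\section{Some applications to counting problems}\label{apps}

The theorem of Egorychev and Falikman \cite{egorychev,falikman}, conjectured by van der Waerden, says that the least permanent of a doubly stochastic $n\times n$ matrix is $n!/n^n$. The exponential rate is $1/e=0.3678\ldots$. For cubic bipartite graphs with $2n$ vertices, Voorhoeve \cite{voorhoeve} proved that there are at least $(4/3)^n$ perfect matchings, and the constant $4/3$ is best possible; see \cite{schrijver}. We can now solve the planar forms of both problems. The \emph{support} of a matrix is the bipartite graph on its rows and columns formed by the non-zero entries.

\begin{theorem}\label{vdw}
\leavevmode
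\begin{enumerate}
\item[(a)] A doubly stochastic $n\times n$ matrix whose support embeds in the sphere or the torus has permanent at least
$$\big(e^{2\Cat/\pi}/4\big)^n=(0.4479\ldots)^n.$$
\item[(b)] A cubic bipartite graph with $2n$ vertices which embeds in the sphere or the torus has at least
$$e^{3n\Lambda(\pi/3)/\pi}=(1.3813\ldots)^n$$
perfect matchings.
\end{enumerate}
Neither constant can be increased, even for the sphere.
\end{theorem}

\begin{proof}
For (a), take both $w$ and $x$ to be the entries of the matrix. By \eqref{main}, the logarithm of the permanent is at least $\sum_eg(x_e)$, where
$$g(t)=t\log t+\Lambda(\pi t)/\pi .$$
We have $g(0)=0$, and $g''(t)=1/t-\pi\cot\pi t>0$ on $(0,1)$. By Euler's formula the support has at most $4n$ edges. Adding zeros, we obtain $4n$ numbers with mean $1/4$. By convexity,
$$\sum_eg(x_e)\ge4n\,g(1/4)=n(2\Cat/\pi-\log4).$$
For (b), take $w\equiv1$ and $x\equiv1/3$.

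To see that (a) is sharp, take the product of a cycle of length $2L$ and a path of length $L$. Give the weight $1/2$ to every second edge of the two boundary cycles, and $1/4$ to all other edges. The matrix is doubly stochastic, and the graphs approximate the square lattice with weight $1/4$. For (b), subdivide each face of an octahedron into $L^2$ triangles and take the dual graph. It is cubic and bipartite, and it approximates the hexagonal lattice. In both cases Lemma \ref{upper} and \eqref{iso} give the matching upper bound.
\end{proof}

In particular \eqref{main} is false for general bipartite graphs, since $1.3813\ldots>4/3$.

Now let $\Gamma$ be a connected planar graph with at least one edge, and let $J_e>0$. The partition function of the Ising model is
$$Z_{\mathrm{Ising}}=\sum_{\sigma:V(\Gamma)\to\{\pm1\}}\exp\Big(\sum_{e=uv}J_e\sigma_u\sigma_v\Big).$$
Define $\theta_e\in(0,\pi/2)$ by $\tan\theta_e=\sinh2J_e$.

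\begin{theorem}\label{ising}
For every such graph and all such couplings,
$$\log Z_{\mathrm{Ising}}\ \ge\ \frac{|V(\Gamma)|}2\log2+
\frac1\pi\sum_e\Big(\theta_e\log\tan\theta_e+\Lambda(\theta_e)+\Lambda\big(\tfrac\pi2-\theta_e\big)\Big).$$
\end{theorem}

\begin{proof}
Draw a small rectangle on each edge $e$. Give the weight $\sin\theta_e=\tanh2J_e$ to its two sides parallel to $e$, and the weight $\cos\theta_e=1/\cosh2J_e$ to the other two. At each corner of a face of $\Gamma$, join the nearest vertices of the two rectangles by an edge of weight $1$. This gives a cubic planar bipartite graph $Q$, and \cite{dubedat,bdt}
$$Z_{\mathrm{Ising}}^2=2^{|V(\Gamma)|}\,Z(Q,w)\prod_e\cosh2J_e .$$
Put the values $\theta_e/\pi$, $\frac12-\theta_e/\pi$ and $\frac12$ on the three kinds of edges, respectively. This is a flow. By Theorem \ref{mainthm},
$$\log Z(Q,w)\ge\frac2\pi\sum_e\Big(\theta_e\log\sin\theta_e+\big(\tfrac\pi2-\theta_e\big)\log\cos\theta_e+\Lambda(\theta_e)+\Lambda\big(\tfrac\pi2-\theta_e\big)\Big).$$
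Substituting this in the previous formula gives the theorem.
\end{proof}

The right side in Theorem \ref{ising} is Baxter's expression for the free energy of the critical model on an isoradial graph \cite{baxter,bdtlocal}. In the theorem the angles $\theta_e$ are subject to no condition at all. For example, at the coupling $\sinh2J=1$ the bound is
$$Z_{\mathrm{Ising}}\ge2^{|V(\Gamma)|/2}\,e^{\Cat|E(\Gamma)|/\pi}.$$
By Onsager's solution, large pieces of the square lattice attain it up to a factor $e^{o(|E(\Gamma)|)}$.

\section{Alternating links}\label{links}

Let $D$ be a connected diagram of a link $K$, with $n\ge1$ crossings, and let $\Gamma$ be one of its checkerboard graphs. The black vertices of $G_\Gamma$ are the crossings of $D$, the white vertices are its faces except for two adjacent ones, and the edges are the corners of these faces. If $D$ is alternating, then $\tau(\Gamma)=\det(K)$ \cite{crowell}.

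For a hyperbolic link, the volume conjecture \cite{kashaev} asserts that the Kashaev invariants satisfy
$$\frac{2\pi}N\log|\langle K\rangle_N|\longrightarrow\vol(S^3\setminus K).$$
The Vol-Det conjecture \cite{ckp} asserts that $\vol(S^3\setminus K)<2\pi\log\det(K)$ if $K$ is also alternating. It has been verified for knots with at most $16$ crossings \cite{ckp}, and for several families, including $2$-bridge links and closed alternating $3$-braids \cite{burton}. Garoufalidis and L\^e \cite{gl} bounded the growth of $\langle K\rangle_N$ in terms of the number of crossings. Theorem \ref{color} gives a bound in terms of the determinant, valid for each $N$.

\begin{theorem}\label{kashaev}
For every connected diagram and every $N\ge2$,
$$|\langle K\rangle_N|\le\tau(\Gamma)^{N-1}.$$
In particular, $|\langle K\rangle_N|\le\det(K)^{N-1}$ for every non-split alternating link. Moreover,
$$\limsup_{N\to\infty}\frac{2\pi}N\log|\langle K\rangle_N|\le2\mathcal V(\Gamma).$$
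\end{theorem}

For alternating links the first bound is an equality at $N=2$, where $|\langle K\rangle_2|=\det(K)$.

Put $M=N-1$. We recall Kashaev's state sum \cite{kashaev95,mm}, in the form used in \cite{yokota,ohtsuki}. Only the moduli of its terms will be needed.

Orient $D$, cut it open along an arc between the two deleted faces, and pull the ends to the top and the bottom, so that these faces become unbounded. Arrange that both strands point downwards at every crossing. Divide the diagram into arcs at the crossings and at the extrema of the height. Label the arcs by residues modulo $N$, with the label $0$ at the two ends. Then $\langle K\rangle_N$ is the sum, over all labelings, of a product of local weights.

\begin{description}
\item[Crossings] Let the labels be $i,j$ at the upper left and right, and $k,l$ at the lower left and right. Give to the top, right, bottom and left corners the numbers in $\{0,\dots,M\}$ which are congruent to
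$$i-j,\qquad j-l,\qquad l-k-1,\qquad k-i .$$
The weight is zero unless these four numbers $m_1,\dots,m_4$ have sum $M$. In that case its modulus is $N/(\{m_1\}!\{m_2\}!\{m_3\}!\{m_4\}!)$.

\item[Extrema] Call an extremum \emph{special} if the strand passes through it in one fixed horizontal direction. At a special maximum the right label must be the left label plus $1$. At a special minimum the left label must be the right label plus $1$. At any other extremum the two labels must agree. The weight has modulus $1$ if the condition holds, and is zero otherwise.
\end{description}

The following observation goes back to Yokota \cite{yokota}.

\begin{lemma}\label{yok}
If a labeling has non-zero weight, then the numbers at the corners of the two unbounded faces vanish, and the other numbers form an $M$-flow on $G_\Gamma$. The labeling is determined by this flow.
\end{lemma}

\begin{proof}
Go counterclockwise around a bounded face. The direction of the strands, relative to the direction of travel, reverses exactly at the corners which are top or bottom corners of their crossings. These two kinds alternate, so there are equally many of each, say $b$.

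Draw the strands nearly vertical at the crossings. The boundary then turns through nearly $\pi$ at each of these $2b$ corners, and through nearly $0$ at the other corners. Its total turning is $2\pi$, so the direction of the strands makes $1-b$ full turns. Hence the special extrema on the boundary, counted as $+1$ where the face is convex and as $-1$ where it is concave, add up to $1-b$.

At each point of division of the boundary, take the label of the preceding arc minus that of the following arc. These differences add up to zero. The extrema contribute $1-b$. The corners contribute the sum of their numbers, plus $b$. So the numbers at the corners of the face add up to $-1$ modulo $N$, and their sum is at least $M$.

There are $n$ bounded faces, and the sum over all corners of all crossings is $nM$. Hence each bounded face has sum exactly $M$, and nothing is left for the unbounded faces. Finally, the numbers at a crossing determine its four labels from any one of them, and the diagram is connected.
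\end{proof}

\begin{proof}[Proof of Theorem \ref{kashaev}]
By Lemma \ref{yok}, Theorem \ref{color} and equation \eqref{power},
$$|\langle K\rangle_N|\le\sum_m\frac{(M+1)^n}{\prod_e\{m_e\}!}\le\sum_m\mathcal N(m)=Z(G_\Gamma)^M=\tau(\Gamma)^{N-1},$$
where $m$ runs over the $M$-flows on $G_\Gamma$. The number of these flows is bounded by a polynomial in $M$. By \eqref{asym}, each term of the first sum is at most $\exp(M\mathcal V(\Gamma)/\pi+o(M))$. This proves the last assertion.
\end{proof}

\begin{corollary}\label{voldet}
Every hyperbolic alternating link satisfies
$$\limsup_{N\to\infty}\frac{2\pi}N\log|\langle K\rangle_N|<2\pi\log\det(K).$$
If it satisfies the volume conjecture, then it satisfies the Vol-Det conjecture.
\end{corollary}

\begin{proof}
A reduced alternating diagram of such a link is connected and prime, so $\Gamma$ has no loops and no cut vertex. Combine Theorem \ref{kashaev} with Lemma \ref{strict}.
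\end{proof}

\subsection{Linear hyperbolic structures}
Flows are also supplied by ideal triangulations. This is easiest to describe for an alternating link $K$ in $T^2\times(-1,1)$, whose diagram divides the torus into disks with at least three sides. Let $G$ be the bipartite graph of all its crossings and faces. The toroidal Vol-Det conjecture of Champanerkar, Kofman and Lal\'{\i}n \cite{ckl} asserts that the hyperbolic volume of the complement is at most $2\pi\,\mathfrak m(G,1)$.

The complement has an ideal triangulation $\mathcal T$ with one tetrahedron for each corner of the diagram \cite{ckpbi}. Each face and each crossing gives an edge of $\mathcal T$, which is surrounded by the tetrahedra of its corners. In each tetrahedron these two edges are opposite.

As in \cite{rcomb}, a \emph{weak linear hyperbolic structure} on $\mathcal T$ gives to each tetrahedron the dihedral angles of an ideal tetrahedron, possibly degenerate, so that the angles around each edge add up to $2\pi$. Its volume is the sum of the volumes of the tetrahedra.

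\begin{theorem}\label{linear}
Every weak linear hyperbolic structure on $\mathcal T$ has volume at most $2\pi\,\mathfrak m(G,1)$. In particular, the toroidal Vol-Det conjecture holds whenever $\mathcal T$ is geometric.
\end{theorem}

\begin{proof}
For a corner $e$, let $2\pi x_e$ be the common dihedral angle of its tetrahedron at the edge of the face and at the edge of the crossing. Then $x$ is a flow on $G$. By Lemma \ref{lob} the total volume is at most $2\mathcal V(x)$. Apply Theorem \ref{torus}.
\end{proof}

By \cite{ckpbi}, the triangulation $\mathcal T$ is geometric whenever the diagram is an edge-to-edge tiling of a Euclidean torus by regular polygons. So the conjecture holds for all of these links.

Ge \cite{ge} has shown that every cusped hyperbolic $3$-manifold has some geometric ideal triangulation. A triangulation read from a diagram need not be geometric, however, and its angles then need not give a flow. This is the obstacle to an unconditional proof of the Vol-Det conjecture by our method. The missing statement is the following.

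\begin{conjecture}\label{conj}
If $\Gamma$ is a checkerboard graph of a diagram of a hyperbolic link $K$, then $\vol(S^3\setminus K)\le2\mathcal V(\Gamma)$.
\end{conjecture}

By Theorem \ref{kashaev} this follows from the volume conjecture, and by Lemma \ref{strict} it implies the Vol-Det conjecture.

\end{document}
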